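\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.3in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{mainthm}[theorem]{Main Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{org}{Organization of the Paper}
\newtheorem*{mainproof}{Proof of Main Theorem \ref{main}}

\def\rrr{\mathbb{R}}
\def\ccc{\mathbb{C}}
\def\zzz{\mathbb{Z}}
\def\ttt{\mathfrak{t}}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\SU}{SU}

\begin{document}

\title[Almost maximal torus symmetry in dimensions $6$ and $7$]{Positively curved $6$- and $7$-manifolds with almost maximal torus symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

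\begin{abstract}
We prove that a closed, simply-connected, positively curved $7$-manifold with an effective isometric $T^3$ action is homeomorphic to the sphere, to an Eschenburg space, or to a circle quotient of $S^3\times S^5$. For $T^2$ actions on positively curved $6$-manifolds we obtain the sharp bound $\chi\leq 6$. These are the two dimensions left open by the classification of manifolds of almost maximal symmetry rank.
\end{abstract}
\maketitle

\section{Introduction}

A torus acting effectively and isometrically on a closed, positively curved $n$-manifold has rank at most $\lfloor (n+1)/2\rfloor$. Grove and Searle \cite{GS} proved this bound and showed that the simply-connected manifolds attaining it are spheres and complex projective spaces. The next rank, $\lfloor (n-1)/2\rfloor$, is called \emph{almost maximal}. Its study begins with the theorem of Hsiang and Kleiner on circle actions in dimension $4$, and it has been completed up to homeomorphism in all dimensions but two.

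The exceptions are dimensions $6$ and $7$, where new examples appear. Wallach's flag manifold $\SU(3)/T^2$ \cite{Wa} has a positively curved metric with $T^2$ symmetry, and infinitely many Eschenburg spaces $\SU(3)/\!\!/S^1$ \cite{Es} have one with $T^3$ symmetry. We address these two dimensions.

\begin{mainthm}\label{main}
Let $M$ be a closed, simply-connected, positively curved Riemannian manifold of dimension $n\in\{6,7\}$, with an effective isometric action of $T^{n-4}$.
\begin{enumerate}
\item If $n=7$, then $M$ is homeomorphic to $S^7$, or it is equivariantly homeomorphic to an Eschenburg space or to a quotient of $S^3\times S^5$ by a free linear circle action.
\item If $n=6$, then $\chi(M)\in\{2,4,6\}$. Moreover $b_2(M)\leq 4$ and $b_3(M)\leq 4$, and if $b_3(M)=0$ then $b_2(M)\leq 2$.
\end{enumerate}
\end{mainthm}

Bott's conjecture predicts that closed, simply-connected manifolds of non-negative curvature are rationally elliptic, and Part 1 confirms this for the manifolds in question. The three values of $\chi$ in Part 2 are attained by $S^6$, $\ccc P^2$'s analogue $\ccc P^3$, and the flag manifold. The previous bound was $\chi\leq 14$; see Amann and Kennard \cite{AK}, where the optimal bound is denoted by $C(6)$ and enters their estimates in higher dimensions. Part 2 says that $C(6)=6$.

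Two questions remain. We do not decide whether the circle quotients of $S^3\times S^5$ actually occur in Part 1. In dimension $6$ we identify the manifold only under an additional hypothesis; see Remark \ref{r:six}.

In the other dimensions the answer is due to Hsiang and Kleiner, Rong, Wilking, and Fang and Rong.

\begin{theorem}\cite{HK,Ro,Wi,FR}\label{t:known}
A closed, simply-connected, positively curved manifold of dimension $n\geq4$, $n\neq 6,7$, with an effective isometric action of a torus of rank $\lfloor (n-1)/2\rfloor$ is homeomorphic to $S^n$, $\ccc P^{n/2}$ or $\mathbb{H}P^2$.
\end{theorem}

In dimensions $4$ and $5$ the orbit space is $3$-dimensional, and its singular points are counted by summing the angles of the triangles they span. The same count underlies the equivariant classification of Grove and Wilking \cite{GW} and its extension to almost non-negative curvature by Harvey and Searle \cite{HS}. In dimensions $6$ and $7$ the orbit space $X$ is $4$-dimensional and the count fails. The space of directions at the most singular points contains three mutually orthogonal directions, so all of its extents exceed $\pi/3$.

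We replace angle sums by the Gauss--Bonnet--Chern integrand, which in dimension $4$ has the sign of the sectional curvature. Each of the most singular points of $X$ turns out to carry exactly $1/4$ of a unit of Euler characteristic (Proposition \ref{p:GB}). To use this one must know $\chi(X)$, and a second difficulty is that a simply-connected $4$-dimensional space may have non-zero $b_2$. We show that $b_2(X)=0$ by Morse theory, using an index estimate in the spirit of Synge and of Wilking \cite{Wi}. Its test fields are antiderivatives of Killing fields (Lemma \ref{l:index}).

\begin{mainproof}
The fixed-point set of an element of the torus has even codimension. We distinguish Case 1, where no element has a fixed-point component of codimension two, from Case 2, where some element does. Case 1 is Proposition \ref{p:case1} and Case 2 is Proposition \ref{p:case2}. \qed
\end{mainproof}

\begin{corollary}
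A closed, simply-connected, positively curved manifold of dimension $n\geq 4$, $n\neq6$, and of almost maximal symmetry rank is homeomorphic to a biquotient. In particular it is rationally elliptic.
\end{corollary}

\begin{proof}
All the manifolds in Theorem \ref{t:known} and in Part 1 of the Main Theorem \ref{main} are biquotients, and simply-connected biquotients are rationally elliptic.
\end{proof}

\begin{org}
Section \ref{s:prelim} describes the local structure of the actions and collects the results we quote. Section \ref{s:tools} contains the Gauss--Bonnet formula, the index estimate, and a procedure for recovering an action from its orbit space. Sections \ref{s:case1} and \ref{s:case2} treat Cases 1 and 2.
\end{org}

\section{Preliminaries}\label{s:prelim}

Unless stated otherwise, a torus $T$ of rank $k$ acts effectively and isometrically on a closed, simply-connected manifold $M$ of dimension $k+4$, and $X=M/T$. We write $K_\xi$ for the Killing field of $\xi\in\ttt$.

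\subsection{Transformation Groups}

\begin{definition}
The action is of \emph{graph type} if no element of $T$ has a fixed-point component of codimension two.
\end{definition}

\begin{lemma}\label{l:local}
For an action of graph type, a non-trivial isotropy group $H$ and its slice representation $V$ have one of the following forms.
\begin{enumerate}
\item[(O)] $H$ is finite and acts freely on the unit sphere of $V=\rrr^4$.
\item[(E)] $V=\rrr\oplus\ccc^2$, and $H=\{t_1t_2=1\}\subset T^2$ acts on $\ccc^2$.
\item[(V)] $V=\ccc^3$ and $H=\{t_1t_2t_3=1\}\subset T^3$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $h=\dim H$. Then $\dim V=4+h$, and $H$ acts on $V$ faithfully and preserves its orientation. If $h=0$ we are in case (O).

If $h>0$, write $V=V_0\oplus\ccc^j$, where $V_0$ is fixed by the identity component of $H$ and $H$ acts diagonally on $\ccc^j$. The identity component is not all of $T^j$, since a coordinate circle would fix a set of codimension two. Thus $h+1\leq j\leq 2+h/2$, and $(h,j)$ is $(1,2)$ or $(2,3)$. Now $\dim V_0\leq1$, so $H$ acts trivially on $V_0$ and lies in $T^j$.

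The group $H$ meets every coordinate circle trivially. Forgetting any one coordinate therefore maps it injectively, and so isomorphically, onto $T^{j-1}$. Hence $H$ is the kernel of a character with all exponents $\pm1$, and we conjugate coordinates to make them $+1$.
\end{proof}

The images in $X$ of the orbits of type (V) are called \emph{vertices}, and we denote their number by $N$. The components of the image of the orbits of type (E) are called \emph{edges}. Vertices and edges form a trivalent graph $\Gamma\subset X$, in which a priori some edges may be circles. The isotropy group of a vertex is the direct product of the circles belonging to any two of the edges there.

We have $\ccc^2/S^1\cong\rrr^3$. The space $\ccc^3/T^2$ is the product of an octant and a circle, with the circle collapsed over the boundary of the octant, so it is homeomorphic to $\rrr^4$. Thus $X$ is an oriented manifold away from the finitely many points of type (O).

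We call an action of graph type \emph{clean} if there are no orbits of type (O) and no edge is a circle. In that case $\Gamma$ has $3N/2$ edges, and the slice theorem makes $X$ a PL manifold with $\Gamma$ as a subcomplex.

A differential form is \emph{basic} if it is invariant and vanishes on the fields $K_\xi$. By a theorem of Koszul \cite{Ko}, the basic forms on an invariant open set $U$ compute $H^*(U/T;\rrr)$.

\subsection{Positive Curvature}

O'Neill's formula \cite{ON} expresses the curvature tensor of the regular part of $X$ as the sum of that of $M$ and a universal quadratic expression in the integrability tensor of the horizontal distribution. In particular, sectional curvature does not decrease on passing to $X$.

Let $\Pf$ denote the Gauss--Bonnet--Chern integrand, normalized so that its integral over a closed manifold is the Euler characteristic. The following fact is due to Milnor and appears in a paper of Chern.

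\begin{theorem}\cite{Ch2}\label{t:milnor}
On a Riemannian $4$-manifold, $\sec\geq0$ implies $\Pf\geq0$, and $\sec>0$ implies $\Pf>0$.
\end{theorem}

We also need the codimension-two case of Wilking's connectedness and periodicity lemmas.

\begin{theorem}\cite[Theorem 2.1, Lemma 2.2]{Wi}\label{t:wilking}
Let $F$ be a closed, totally geodesic submanifold of codimension two in a closed, simply-connected, positively curved manifold $M$ of dimension $n\geq5$. Then $F\to M$ is $(n-3)$-connected. Multiplication by the class dual to $F$ gives maps $H^i(M;\zzz)\to H^{i+2}(M;\zzz)$ that are surjective for $1\leq i<n-3$ and injective for $1<i\leq n-3$.
\end{theorem}

\section{Four-dimensional orbit spaces}\label{s:tools}

\subsection{A Gauss--Bonnet Formula}

\begin{proposition}\label{p:GB}
If the action is clean and $M$ has non-negative curvature, then
\[\int_{X\setminus\Gamma}\Pf=\chi(X)-\frac N4 .\]
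Consequently $N\leq4\chi(X)$, and the inequality is strict if $M$ is positively curved.
\end{proposition}

\begin{proof}
We first prove the formula with an unknown universal constant in place of $1/4$, and then evaluate the constant on an example.

\emph{Curvature near $\Gamma$.} Let $\Omega$ be the curvature of $X\setminus\Gamma$ and let $\rho$ be the distance to $\Gamma$. At an orbit with isotropy group $H$, write $T=T'\times H$. The normal exponential map identifies a tube about the orbit with the product of $T'$ and a ball in $V$.

The vertical distribution is spanned by the coordinate fields of $T'$ together with the following fields. Near an edge we take $(0,iz_1,-iz_2)$. Near a vertex, in the region $|z_1|\geq|z_2|\geq|z_3|$, we take $(iz_1,-iz_2,0)$ and $(0,iz_2,-iz_3)$, and similarly in the other five regions. After normalization all these fields are uniformly independent and have derivatives of size $O(1/\rho)$. The integrability tensor is therefore $O(1/\rho)$, and by O'Neill's formula
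\begin{equation}\label{e:curv}
|\Omega|\leq C\rho^{-2}.
\end{equation}
The same description shows that, if we blow up $X$ at a point of $\Gamma$, then the metric and its curvature converge, locally uniformly off the singular set, to those of the Euclidean model $V/H$. This convergence is uniform as the point varies in a compact part of an edge.

\emph{A gradient field.} Mark one point in each edge. Choose a smooth invariant function $f$ on $M$ with the following properties. In orthonormal slice coordinates, $f=|z|^2/2$ near each vertex and $f=1-s^2/2+|z|^2/2$ near each marked point, where $(s,z)\in\rrr\oplus\ccc^2$. There are no other critical points over $\Gamma$, and $f$ is a Morse function on $X\setminus\Gamma$.

Let $I$ be the sum of the indices of the zeros of $\nabla f$ in $X\setminus\Gamma$. Up to homotopy, the sublevel sets of $f$ in $X$ acquire a $0$-cell at each vertex and a $1$-cell at each marked point. Hence
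\begin{equation}\label{e:morse}
\chi(X)=I+N-\tfrac32N .
\end{equation}
Put $v=\nabla f/|\nabla f|$. The Hessian of $f$ on $X\setminus\Gamma$ is bounded, because it is the restriction of the Hessian on $M$ to horizontal vectors.

By Chern \cite{Ch1}, wherever $v$ is defined we have $\Pf=d\Pi$, where $\Pi$ is a universal linear combination of the $3$-forms
\[\sum\epsilon_{ijlm}\,v_i\,Dv_j\wedge Dv_l\wedge Dv_m\qquad\text{and}\qquad\sum\epsilon_{ijlm}\,v_i\,Dv_j\wedge\Omega_{lm}.\]
Remove from $X$ the balls of radius $r$ about the vertices, the marked points and the zeros of $\nabla f$, and also the tubes of radius $\delta\ll r$ about the remaining parts of the edges. We apply Stokes' theorem to what is left, let $\delta\to0$, and then let $r\to0$. The integral of $\Pf$ converges to $\int_{X\setminus\Gamma}\Pf$, since $\Pf\geq0$. As usual, the spheres about the zeros in $X\setminus\Gamma$ contribute $I$ in the limit.

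\emph{The tubes contribute nothing.} Fix $r$. The boundary of a tube has volume $O(\delta^2)$, and $Dv$ is bounded on it. Choose a frame $\partial_s,\partial_\rho,e_1,e_2$ with $\partial_s$ along the edge. As $\delta\to0$, $v$ tends to $\pm\partial_s$, and $\delta^2\Omega$ tends to the curvature of $\rrr\times(\ccc^2/S^1)$. The only non-zero component of the latter is $\Omega_{12}$, a constant multiple of $e^1\wedge e^2$. The density of $\Pi$ on the boundary of the tube is thus
\[\mathrm{const}\cdot\delta^{-2}\langle\nabla_{\partial_s}v,\partial_\rho\rangle+o(\delta^{-2}).\]
At a point over the edge, $\Hess f$ is invariant under the isotropy circle, so it has no mixed term between $\rrr$ and $\ccc^2$. Therefore $\langle\nabla_{\partial_s}v,\partial_\rho\rangle\to0$, and the integral tends to zero.

\emph{The balls contribute universal constants.} Rescale by $1/r$ about a vertex or a marked point. On the unit sphere, $v$ and $Dv$ are bounded and converge to their counterparts in the Euclidean model. By \eqref{e:curv} we have $|\Pi|\leq C(1+\rho^{-2})$ there. This bound is integrable, since the sphere is $3$-dimensional and meets $\Gamma$ in finitely many conical points. By dominated convergence the contributions tend to constants $\nu_V$ and $\nu_E$ that depend only on the models (V) and (E).

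We conclude that $\int\Pf=I+\nu_VN+\frac32\nu_EN$. By \eqref{e:morse}, there is a constant $\kappa$, independent of $M$ and of $k$, such that
\[\int_{X\setminus\Gamma}\Pf=\chi(X)-\kappa N .\]

\emph{The constant.} Let $\{t_1t_2t_3=1\}\subset T^3$ act on a product of three round $2$-spheres. This action is clean, with $N=8$. Its orbit space is $[0,\pi]^3\times S^1$ with the circle collapsed over the boundary of the cube, which is a $4$-sphere. The quotient metric has the form
\[dr_1^2+dr_2^2+dr_3^2+\ell(r_1,r_2,r_3)^2\,d\theta^2 .\]
The curvature forms $\Omega_{ij}$ with $i,j\leq3$ vanish, and every term of $\Pf$ contains one of them. Hence $0=2-8\kappa$, and $\kappa=1/4$.

The last assertion of the proposition follows from Theorem \ref{t:milnor}.
\end{proof}

The example shows that the inequality $N\leq4\chi(X)$ is sharp in non-negative curvature.

\subsection{Closed Geodesics in the Orbit Space}

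In this subsection $T$ is any torus acting isometrically on any closed manifold $M$. Consider the Hilbert manifold
\[\Lambda=\Lambda(M)=\{(c,t)\in H^1([0,1],M)\times T: c(1)=t\,c(0)\}\]
and the energy $E=\frac12\int|c'|^2$. A tangent vector at $(c,t)$ is a pair $(Y,\xi)$ with $Y(1)=t_*Y(0)+K_\xi$. Since $M$ and $T$ are compact, $E$ satisfies the Palais--Smale condition, just as for isometry-invariant geodesics \cite{Gr}. The first variation formula shows that $(\gamma,t)$ is critical exactly when $\gamma$ is a geodesic orthogonal to the orbits and $\gamma'(1)=t_*\gamma'(0)$.

\begin{lemma}\label{l:index}
Let $M$ be positively curved and let $(\gamma,t)$ be a critical point with $\gamma$ non-constant. If the restrictions of the fields $K_\xi$ to $\gamma$ form a space of dimension $m$, then the index of $(\gamma,t)$ is at least $m$.
\end{lemma}

\begin{proof}
Call a field $U$ along $\gamma$ \emph{periodic} if $U(1)=t_*U(0)$. Each $K=K_\xi$ is periodic and normal to $\gamma$. For a periodic normal field $U$, put $b_\tau(s)=\exp_{\gamma(s)}(\tau U(s))$ and consider the curve in $\Lambda$ given by
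\[c_\tau(s)=\exp(-\tau s\xi)\,b_\tau(s),\qquad t_\tau=\exp(-\tau\xi)\,t .\]
Its initial velocity is $(U-sK,-\xi)$, and $|c_\tau'|=|b_\tau'-\tau K(b_\tau)|$. As $\nabla K$ is skew-symmetric,
\[\frac{d}{d\tau}\Big|_{\tau=0}\int\langle b_\tau',K(b_\tau)\rangle=\int\langle U',K\rangle-\langle U,K'\rangle=2\int\langle U',K\rangle,\]
where the boundary terms cancel by periodicity. Therefore
\[\frac{d^2}{d\tau^2}\Big|_{\tau=0}E=\int|U'|^2-4\langle U',K\rangle+|K|^2-\langle R(U,\gamma')\gamma',U\rangle .\]
If $U'=K$, this equals
\begin{equation}\label{e:neg}
-\int 2|K|^2+\langle R(U,\gamma')\gamma',U\rangle,
\end{equation}
which is negative unless $U$ and $K$ both vanish.

Let $\xi$ range over an $m$-dimensional subspace of $\ttt$ on which $\xi\mapsto K_\xi|_\gamma$ is injective. A normal solution of $U'=K_\xi$ is determined by $\xi$ and $U(0)$, which give $m+\dim M-1$ parameters. Periodicity imposes $\dim M-1$ linear conditions. So the pairs $(U,\xi)$ with $U$ periodic form a space of dimension at least $m$, and by \eqref{e:neg} the Hessian is negative definite on it.
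\end{proof}

\subsection{Recovering the Action}

We return to the standing assumptions. Suppose that the action is clean and that $X$ is a homotopy $4$-sphere. The method of reading off an action from a weighted graph in a sphere is modeled on \cite{Fi,GW}. For actions with fixed points, a reconstruction theorem close to Lemma \ref{l:recover} is due to Ayzenberg \cite{Ay}.

Over $X\setminus\Gamma$ the orbit map is a principal $T$-bundle. Its total space is the complement in $M$ of submanifolds of codimension at least four, so it has the same $\pi_1$ and $\pi_2$ as $M$. The base is simply connected. The homotopy sequence of the bundle therefore reads
\begin{equation}\label{e:euler}
0\longrightarrow\pi_2(M)\longrightarrow H_2(X\setminus\Gamma;\zzz)\overset{e}{\longrightarrow}\pi_1(T)\longrightarrow0,
\end{equation}
and the homomorphism $e$ classifies the bundle. By Alexander duality the middle group is free of rank $b_1(\Gamma)$. Over the meridian $2$-sphere of an edge the bundle is induced from the Hopf fibration, so $e$ sends this sphere to a generator of the fundamental group of the isotropy circle of the edge. Thus $e$ determines all the isotropy groups.

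\begin{lemma}\label{l:recover}
Let $M$ and $M'$ be two such $T$-manifolds. A homeomorphism $(X,\Gamma)\to(X',\Gamma')$ that carries $e$ to $e'$ is covered by an equivariant homeomorphism $M\to M'$.
\end{lemma}

\begin{proof}
Identify the two orbit spaces, and choose an isomorphism $\lambda$ of the principal bundles over $X\setminus\Gamma$. We modify $\lambda$ so that it extends, first over the edges and then over the vertices.

Let $Z$ be an open edge, with isotropy group $H$. Choose a neighborhood $U$ of $Z$ homeomorphic to $Z\times\rrr^3$ that meets no other part of $\Gamma$, with different edges receiving disjoint neighborhoods. Over $U$, both $M/H$ and $M'/H$ are principal $T/H$-bundles. They are trivial, so there is an isomorphism $\mu$ between them.

On the simply-connected set $U\setminus Z$, the map induced by $\lambda$ differs from $\mu$ by $\exp\varphi$ modulo $H$, for some continuous $\varphi\colon U\setminus Z\to\ttt$. Replace $\lambda$ by $\exp(-\eta\varphi)\lambda$, where $\eta$ is a cut-off function that equals $1$ near $Z$ and whose support is closed in the complement of the vertices. Then $\lambda$ induces $\mu$ near $Z$. The maps $M\to M/H$ and $M'\to M'/H$ are proper, and they are bijective over $Z$. Hence $\lambda$ and its inverse extend continuously over $Z$.

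We now have an equivariant homeomorphism over the complement of the vertices. The same argument applies when $Z$ is a vertex, $H$ is its isotropy group and $U$ is an open ball about it, because $U\setminus Z$ is again simply connected.
\end{proof}

We use the following three models $W$, each with the action of a torus $T_W$.
\begin{enumerate}
\item $W=S^7\subset\ccc^4$ and $T_W=\{t_1\cdots t_4=1\}$. The graph is the $1$-skeleton $K_4$ of a tetrahedron.
\item $W=S^3\times S^5\subset\ccc^2\times\ccc^3$ and $T_W=\{t_1\cdots t_5=1\}$. The graph is the $1$-skeleton of a triangular prism.
\item $W=\SU(3)$. The torus $T_W$ is the group of pairs $(s,t)$ of diagonal unitary matrices with $\det s=\det t$, modulo scalars, and it acts by $A\mapsto sAt^{-1}$.
\end{enumerate}
In the third model, a matrix that splits into $d$ blocks after permuting rows and columns has as isotropy group a torus of rank $d-1$. The vertices correspond to the six permutations, and two of them are adjacent when they differ by a transposition. So the graph is $K_{3,3}$.

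All three actions are clean. In the first two, the orbit space is the product of a $3$-dimensional polytope and a circle, with the circle collapsed over the boundary, so it is $S^4$. In the third it is the quotient of the flag manifold by its maximal torus, which is $S^4$ by Buchstaber and Terzi\'c \cite{BT}. Since each $W$ is $2$-connected, \eqref{e:euler} shows that $e_W$ is an isomorphism.

\begin{proposition}\label{p:models}
Suppose that the action is clean, that $X$ is a homotopy $4$-sphere, and that $\Gamma$ is isomorphic to the graph of one of the three models $W$. Then $M$ is equivariantly homeomorphic to $W/C$ for a subtorus $C\subset T_W$ acting freely.
\end{proposition}

\begin{proof}
By general position, homotopic PL embeddings of a graph in a PL $4$-manifold are ambient isotopic \cite{Hu}. As $X$ is simply connected, we can move $\Gamma$ to a standard position inside a PL ball. By Freedman's theorem \cite{Fr}, the closure of the complement of this ball is homeomorphic to a ball. The same applies to $W/T_W$, so we may identify the pair $(X,\Gamma)$ with that of the model.

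The surjection $e\circ e_W^{-1}\colon\pi_1(T_W)\to\pi_1(T)$ comes from an epimorphism $T_W\to T$ with connected kernel $C$. This epimorphism maps the circle of each edge of $W$ isomorphically onto the corresponding circle for $M$. It therefore does the same for the group of each vertex, which is the direct product of two such circles. Hence $C$ meets all isotropy groups trivially and acts freely. The $T$-manifold $W/C$ has the same pair $(X,\Gamma)$ and the same class $e$ as $M$, and Lemma \ref{l:recover} applies.
\end{proof}

\section{Case 1: No fixed-point set of codimension two}\label{s:case1}

Throughout this section $M$ is as in the Main Theorem \ref{main} and the action is of graph type. We show that $X$ is a homotopy sphere, count the vertices with Proposition \ref{p:GB}, and then identify $M$ with Proposition \ref{p:models}.

\begin{lemma}\label{l:edges}
Every edge is an arc joining two distinct vertices. If $n=7$, then two vertices are joined by at most one edge.
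\end{lemma}

\begin{proof}
Let $H$ be the isotropy circle of an edge, and let $F$ be the component of the fixed-point set of $H$ that lies over its closure. It is totally geodesic and of dimension $n-4\geq2$, so it is positively curved and has finite fundamental group. The torus acts on $F$ with cohomogeneity one, and $F/T$ must be an interval. Its endpoints are vertices $p$ and $q$.

Let $n=7$. If the isotropy groups $T_p$ and $T_q$ were equal, then $F$ would fiber over the circle $T/T_p$, contradicting the finiteness of $\pi_1(F)$. But the circles of two different edges from $p$ to $q$ would generate both $T_p$ and $T_q$.
\end{proof}

We refer to the submanifolds $F$ in this proof as \emph{edge manifolds}.

\begin{proposition}\label{p:b2}
We have $H^2(X;\rrr)=0$.
\end{proposition}

\begin{proof}
Write $\Lambda^0=\{E=0\}$ and $\Lambda^{<a}=\{E<a\}$.

\emph{Critical points.} Let $(\gamma,t)$ be a non-constant critical point. Since $\gamma$ is orthogonal to the orbits, it does not lie in the orbit over a vertex. By Lemma \ref{l:local}, the subalgebra of $\ttt$ whose fields vanish along $\gamma$ has dimension at most one, and if it is non-zero then $\gamma$ lies in an edge manifold $F$. We apply Lemma \ref{l:index} to $M$ and to $F$. As $k\geq2$, one of the following holds:
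\begin{enumerate}
\item[(a)] the index of $(\gamma,t)$ is at least two;
\item[(b)] $(\gamma,t)$ lies in $\Lambda(F)$ for an edge manifold $F$, and its index in $\Lambda(F)$ is at least one.
\end{enumerate}
Lemma \ref{l:index} also shows that $E$ has no local minimum of positive energy on $\Lambda$ or on any $\Lambda(F)$. By the Palais--Smale condition, every component of $\Lambda^{<a}$ and of $\Lambda(F)^{<a}$ meets $\Lambda^0$.

\emph{A closed form on $\Lambda$.} Let $\omega$ be a closed basic $2$-form on $M$. We must show that it has a basic primitive. Define a $1$-form on $\Lambda$ by
\[\alpha(Y,\xi)=\int_0^1\omega(Y,c')\,ds .\]
It is closed by Stokes' theorem: the contributions of the two endpoints cancel because $\omega$ is basic. It vanishes on each $\Lambda(F)$, since a basic $2$-form on a manifold of cohomogeneity one is zero. If $\omega=d\beta$ near $c$ with $\beta$ invariant, then
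\begin{equation}\label{e:prim}
d\Big(\int_c\beta\Big)(Y,\xi)=\alpha(Y,\xi)+\beta(K_\xi)\big|_{c(1)} .
\end{equation}

Call $a>0$ \emph{good} if $\alpha$ has a primitive $A$ on $\Lambda^{<a}$ that vanishes on $\Lambda^0$. Such a primitive is unique, and it vanishes on each $\Lambda(F)^{<a}$, because all components of these sets meet $\Lambda^0$. We claim that every $a$ is good.

\emph{Small values are good.} On a tube about any orbit, $\omega$ has a basic primitive. By \eqref{e:prim}, each point of $\Lambda^0$ has a ball about it on which $\alpha$ has a primitive vanishing on $\Lambda^0$. Two such primitives agree near any point of $\Lambda^0$ in their common domain. After shrinking the balls, they patch together on a neighborhood of the compact set $\Lambda^0$. This neighborhood contains $\Lambda^{<a}$ for small $a$.

\emph{Passing a level.} By uniqueness, a finite supremum of good values is good. So it suffices to show that if $a$ is good, with primitive $A$, then $a+\epsilon$ is good for some $\epsilon>0$.

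Let $z$ be a critical point at level $a$. Put $j=2$ in case (a), and $j=1$ otherwise. Choose a chart $D^j\times B$ centered at $z$, where $B$ is a ball in a Hilbert space, such that $E$ is strictly concave on every disk $D^j\times\{w\}$ and $E<a$ on $\partial D^j\times B$. When $j=1$, arrange that $D^1\times\{0\}\subset\Lambda(F)$. By concavity, every point of the chart with $E<a$ can be joined to $\partial D^j\times B$ within its disk without increasing $E$.

Let $A_z$ be a primitive of $\alpha$ on the chart. The difference $A-A_z$ is locally constant where $E<a$. If $j=2$, that set is connected, and we can normalize $A_z$ so that $A_z=A$ on it. If $j=1$, normalize $A_z$ to vanish on $D^1\times\{0\}$. The set where $E<a$ has at most two components, each containing an endpoint of $D^1\times\{0\}$. Since $A$ vanishes at these endpoints, we again have $A_z=A$ on it.

Every critical point at level $a$ lies in the closure of $\Lambda^{<a}$. Hence two of the functions $A_z$ agree near any such point in their common domain. After shrinking the charts, they patch with $A$ to give a primitive on an open set containing $\Lambda^{<a}$ and all critical points at level $a$. By the deformation lemma, $\Lambda^{<a+\epsilon}$ can be deformed into this open set for small $\epsilon$, keeping $\Lambda^0$ fixed. Thus $a+\epsilon$ is good, and the claim is proved.

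\emph{Conclusion.} We have found a primitive of $\alpha$ on $\Lambda$ that vanishes on $\Lambda^0$. A map $S^2\to M$ can be viewed as a path in $\Lambda$, with $t=1$, that begins and ends in $\Lambda^0$. So $\omega$ integrates to zero over every $2$-sphere. Since $M$ is simply connected, $\omega=d\beta$, and by averaging we may take $\beta$ invariant.

As $\omega$ is basic, each function $\beta(K_\xi)$ is constant. These constants define an invariant $1$-form on $T$, and by \eqref{e:prim} its pullback to $\Lambda$ is exact. The fibration $\Lambda\to T$ has connected fibers, because $M$ is simply connected, so it is surjective on fundamental groups. The form on $T$ therefore vanishes, which means that $\beta$ is basic.
\end{proof}

\begin{corollary}\label{c:sphere}
The action is clean, $X$ is a homotopy $4$-sphere, and $N\in\{2,4,6\}$.
\end{corollary}

\begin{proof}
Remove from $X$ an open conical neighborhood of each point of type (O), obtaining a compact oriented $4$-manifold $X'$. Its preimage in $M$ is simply connected, since the orbits removed have codimension four. As $T$ is connected, $X'$ is simply connected too.

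The components of $\partial X'$ are rational homology spheres, so Proposition \ref{p:b2} gives $b_2(X')=0$. Hence $H_2(X',\partial X';\zzz)\cong H^2(X';\zzz)=0$, and $H_1(\partial X';\zzz)$ injects into $H_1(X';\zzz)=0$. A point of type (O) with isotropy group $H$ would contribute $H_1(S^3/H;\zzz)=H$ to this group. So there are no such points, and $X=X'$ is a homotopy sphere. By Lemma \ref{l:edges} the action is clean.

Proposition \ref{p:GB} now gives $N<8$. The number $N$ is even because $\Gamma$ is trivalent, and $\Gamma$ is non-empty by \eqref{e:euler}.
\end{proof}

\begin{proposition}\label{p:case1}
The Main Theorem \ref{main} holds for actions of graph type.
\end{proposition}

\begin{proof}
Let $n=7$. By Lemma \ref{l:edges} and Corollary \ref{c:sphere}, $\Gamma$ is a trivalent graph on at most six vertices, without loops or multiple edges. It is therefore $K_4$, the prism graph, or $K_{3,3}$. By Proposition \ref{p:models}, $M$ is equivariantly homeomorphic to $W/C$, where $C$ has rank $\dim W-7$. In the three cases this is $S^7$, a free linear circle quotient of $S^3\times S^5$, and an Eschenburg space.

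Let $n=6$. The vertices correspond to the fixed points of $T$, so $\chi(M)=N\in\{2,4,6\}$. Let $d$ be the number of components of $\Gamma$. Then $d\leq N/2\leq3$ and $b_1(\Gamma)=N/2+d$. By \eqref{e:euler} and Poincar\'e duality,
\[b_2(M)=\frac N2+d-2,\qquad b_3(M)=2+2b_2(M)-N=2d-2 .\]
Both numbers are at most $4$. If $b_3(M)=0$, then $d=1$ and $b_2(M)\leq2$.
\end{proof}

\begin{remark}\label{r:six}
When $n=6$, the edge manifolds are invariant $2$-spheres, and our arguments do not prevent two of them from sharing both poles. If no two do, then $\Gamma$ has no multiple edges and Proposition \ref{p:models} applies. In that case $M$ is equivariantly homeomorphic to $\ccc P^3$, to a biquotient $\SU(3)/\!\!/T^2$, or to a free linear $T^2$ quotient of $S^3\times S^5$.
\end{remark}

\section{Case 2: A fixed-point set of codimension two}\label{s:case2}

The remaining case follows from known results.

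\begin{proposition}\label{p:case2}
Let $M$ be as in the Main Theorem \ref{main}, and suppose that some element of $T$ has a fixed-point component $F$ of codimension two. If $n=7$, then $M$ is homeomorphic to $S^7$. If $n=6$, then $b_2(M)\leq1$ and $b_3(M)=0$, so that $\chi(M)\in\{2,4\}$.
\end{proposition}

\begin{proof}
The submanifold $F$ is totally geodesic, so Theorem \ref{t:wilking} applies. We use integer coefficients. In both dimensions $H^1(M)=0$ surjects onto $H^3(M)$, so $H^3(M)=0$.

If $n=7$, then $H^3(M)$ surjects onto $H^5(M)$, and there are injections $H^2(M)\to H^4(M)\to H^6(M)=0$. Hence $M$ is a homotopy sphere, and so it is homeomorphic to $S^7$.

If $n=6$, then $F\to M$ is $3$-connected, so $F$ is simply connected and $b_2(F)=b_2(M)$. The torus preserves $F$. The kernel of its action on $F$ acts faithfully on a normal plane, and so has dimension at most one. Thus $F$ is a positively curved $4$-manifold with an isometric circle action, and $b_2(F)\leq1$ by \cite{HK}.
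\end{proof}

\end{document}
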